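# Greenberg's trivial zero formula for symmetric powers and self-dual representations of GL(2n+1)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the leading term formula in Greenberg's trivial zero conjecture for ordinary self-dual cuspidal representations of $\mathrm{GL}_{2n+1}$ over a totally real field, assuming that the Galois representation is irreducible and that every prime above $p$ contributes a trivial zero. The zero may have any order, and good reduction at $p$ is allowed. In particular the formula holds for $\mathrm{Sym}^2,\mathrm{Sym}^6,\mathrm{Sym}^{10},\dots$ of every nearly ordinary non-CM Hilbert modular form. The proof expresses the $\mathcal L$-invariant as a $p$-adic average of Gross regulators of CM fields.

## 1. Introduction

### 1.1 Setting

Fix a prime $p$ and an isomorphism $\mathbb C\cong\overline{\mathbb Q}_p$. Let $F$ be a totally real field with $e$ primes $\mathfrak p$ above $p$. Put $F_p=F\otimes\mathbb Q_p$ and $O_p=O_F\otimes\mathbb Z_p$. We write $q_v$ for the size of the residue field at $v$. Uniformizers correspond to geometric Frobenius elements, and $\gamma$-factors are taken for the standard additive character $\psi$.

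Let $n\ge1$ and let $\Pi$ be a self-dual, regular algebraic, cuspidal representation of $\mathrm{GL}_{2n+1}(\mathbb A_F)$. Let $\chi$ be its central character and $\rho$ its self-dual $p$-adic Galois representation. At an embedding $\tau$ of $F$ the infinitesimal character is $\{0,\pm h_{\tau,j}\}$, with integers $h_{\tau,1}>\dots>h_{\tau,n}>0$. We always assume:

* **(Crit)** $\chi_v(-1)=(-1)^{n+1}$ for all $v\mid\infty$. Equivalently, $s=1$ is critical.
* **(Ord)** For each $\mathfrak p\mid p$, the cuspidal support of $\Pi_{\mathfrak p}$ consists of characters $\alpha_1^{\pm1},\dots,\alpha_n^{\pm1},\chi_{\mathfrak p}$, and $\theta_j=\alpha_j\prod_{\tau\mid\mathfrak p}\tau^{h_{\tau,j}}$ takes unit values.

Then $\rho|_{G_{\mathfrak p}}$ is upper triangular with diagonal $\theta_1,\dots,\theta_n,\chi_{\mathfrak p},\theta_n^{-1},\dots,\theta_1^{-1}$. Let $\mathrm{Fil}^+_{\mathfrak p}\subset\mathrm{Fil}^0_{\mathfrak p}$ be the steps of this flag of dimensions $n$ and $n+1$.

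Let $\Gamma$ be the Galois group of the cyclotomic $\mathbb Z_p$-extension of $F$, viewed as a quotient of the idele class group. Let $\langle\cdot\rangle$ be its character $\varpi_v\mapsto\langle q_v\rangle$, and put $\Lambda=O_{\mathbb C_p}[[\Gamma]][1/p]$. For $\eta$ of finite order on $\Gamma$, the Coates–Perrin-Riou factor is
$$\mathcal E(s,\eta)=\prod_{\mathfrak p\mid p}\Big(\gamma(s,\chi_{\mathfrak p}\eta_{\mathfrak p})\prod_{j=1}^n\gamma(s,\alpha_j\eta_{\mathfrak p})\Big)^{-1}.$$
There is a unique $\mathscr L_p(\Pi)\in\operatorname{Frac}\Lambda$, regular at every finite order $\eta$, with
$$\mathscr L_p(\Pi)(\eta)=\mathcal E(1,\eta)\,L^{(p)}(1,\Pi\otimes\eta)\tag{1}$$
(Proposition 6). Here $L^{(p)}$ omits the factors above $p$ and $\infty$. We omit the complex period, since dividing by it rescales both sides of every formula by the same constant. Put $L_p(s,\Pi)=\mathscr L_p(\Pi)(\langle\cdot\rangle^{1-s})$.

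Suppose now that $\chi_{\mathfrak p}=1$ for all $\mathfrak p\mid p$. Over $\mathbb Q$ this is exactly the case in which there is a trivial zero at $s=1$. The number
$$\mathcal E^*=\lim_{s\to1}\ \mathcal E(s,\mathbf 1)\prod_{\mathfrak p}(1-q_{\mathfrak p}^{s-1})^{-1}$$
is finite and nonzero, and $L^{(p)}(1,\Pi)\ne0$ by Jacquet–Shalika.

Let $\mathcal S(\rho)\subset H^1(F,\rho)$ consist of the classes that are unramified outside $p$ and come from $H^1(F_{\mathfrak p},\mathrm{Fil}^0_{\mathfrak p})$ at each $\mathfrak p$. Bases of the lines $\mathrm{Fil}^0_{\mathfrak p}/\mathrm{Fil}^+_{\mathfrak p}$ and class field theory give a map
$$\mathrm{loc}:\mathcal S(\rho)\to\operatorname{Hom}_{\rm cts}(F_p^\times,\overline{\mathbb Q}_p).$$
Put $o_{\mathfrak p}=\operatorname{ord}_{\mathfrak p}$ and $\ell_{\mathfrak p}=\log_p\circ N_{F_{\mathfrak p}/\mathbb Q_p}$, where $\log_pp=0$. For an $e\times e$ matrix $\mathcal L$ put
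$$\mu^{\mathcal L}_{\mathfrak q}=\ell_{\mathfrak q}-\sum_{\mathfrak p}\mathcal L_{\mathfrak p\mathfrak q}\,o_{\mathfrak p}.$$
We call $\mathcal L$ an **$\mathcal L$-matrix of $\rho$** if every $\mu_{\mathfrak q}^{\mathcal L}$ lies in the image of $\mathrm{loc}$. Changing the bases conjugates $\mathcal L$ by a diagonal matrix.

A class whose image under $\mathrm{loc}$ is unramified lies in $H^1_g(F,\rho)$, which equals $H^1_f(F,\rho)$ by purity. So under Greenberg's standing hypothesis $H^1_f(F,\rho)=0$ there is at most one $\mathcal L$-matrix. Its determinant is Greenberg's invariant $\mathcal L(\rho)$ [Gr, Hi], normalized so that Tate curves give $\log_pq/\operatorname{ord}_pq$. (Working with $\operatorname{Ind}_F^{\mathbb Q}\rho$ divides this invariant by the product of the residue degrees and multiplies $\mathcal E^*$ by the same number.)

### 1.2 Results

**Theorem A.** *Assume (Crit) and (Ord), that $\chi_{\mathfrak p}=1$ for all $\mathfrak p\mid p$, and that $\rho$ is irreducible. Then $\rho$ has an $\mathcal L$-matrix $\mathcal L$ such that*
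$$L_p(s,\Pi)=\det\mathcal L\cdot\mathcal E^*\,L^{(p)}(1,\Pi)\,(s-1)^e+O\big((s-1)^{e+1}\big).$$
*In particular, if $H^1_f(F,\rho)=0$, the formula holds with Greenberg's invariant $\mathcal L(\rho)$.*

There is no further condition on $p$, the level, or the residual representation.

**Corollary B.** *Let $f$ be a non-CM Hilbert cusp form of regular algebraic weight, nearly ordinary at all $\mathfrak p\mid p$. Let $\chi$ be a character with $\chi^2=1$, of sign $(-1)^{n+1}$ at each real place, and trivial at all $\mathfrak p\mid p$. Put $\rho=\mathrm{Sym}^{2n}\rho_f\otimes(\det\rho_f)^{-n}\otimes\chi$, and let $\Pi$ be the corresponding automorphic representation. Then $\mathcal L(\rho)$ is defined, and*
$$\lim_{s\to1}\frac{L_p(s,\Pi)}{(s-1)^e}=\mathcal L(\rho)\,\mathcal E^*\,L^{(p)}(1,\Pi).$$

For an elliptic curve over $\mathbb Q$ with good ordinary reduction, $\mathrm{Sym}^m$ has a critical trivial zero exactly when $m\equiv2\pmod4$. For non-CM curves, Corollary B with $\chi=1$ treats all these $m$.

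**Corollary C.** *In Corollary B, suppose that $f$ corresponds to an elliptic curve with multiplicative reduction at all $\mathfrak p\mid p$, and that $p$ splits completely in $F$. Then $L_p(s,\Pi)$ vanishes at $s=1$ to order exactly $[F:\mathbb Q]$.*

We do not prove that $\mathcal L(\rho)\ne0$ in general.

### 1.3 Earlier work

The conjecture is due to Greenberg [Gr] and was extended by Benois [Be]. For $\mathrm{GL}_1$ it is the Gross–Stark conjecture, proved by Dasgupta–Kakde–Ventullo [DKV]. For central zeros on $\mathrm{GL}_2$ see Greenberg–Stevens [GS], Spiess [Sp] and Barrera–Dimitrov–Jorza [BDJ]. In higher rank the best previous results are the following.

* **Steinberg-type zeros.** Greenberg–Tilouine and Rosso [R1, R2] treated $\mathrm{Sym}^2$ of a form that is Steinberg at $p$. Rosso [R3] treated Hilbert forms with $p$ inert, and some special higher order cases. Rosso [R4] and Liu–Rosso [LR] treated simple semistable zeros of Siegel forms over $\mathbb Q$. Barrera Salazar–Graham–Williams [BGW] treated Steinberg representations of $\mathrm{GL}_3/\mathbb Q$, without assuming self-duality.
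* **Good reduction.** Dasgupta [Da] treated $\mathrm{Sym}^2$ over $\mathbb Q$, using Beilinson–Flach elements. Harron [Ha] treated symmetric powers of CM forms, where the $L$-function factors.

As Rosso explains in [R1, §2], the Greenberg–Stevens method meets two obstacles here. At good primes the vanishing Euler factor is identically zero in the family, and the method does not reach higher derivatives. Theorem A overcomes both. As far as I know, no case with $\rho$ irreducible and good reduction at $p$ was known for $n\ge2$. For general Hilbert modular forms the result is new already for $n=1$.

### 1.4 Method and inputs

As in [R1], we use the pull-back formula. It writes $L_p$ as a limit of sums of Fourier coefficients of an Eisenstein series on $\mathrm{Sp}_{4n}$. Each coefficient contains the $p$-adic $L$-function of a CM quadratic character, and its leading term is given by a Gross regulator. By the Siegel–Weil formula, the resulting sum runs over compact torus orbits on a definite group $\mathrm{SO}_{2n+2}$.

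The new point is that a single continuous function has, on every such orbit, mean equal to the Gross regulator. This function comes from a natural cohomological operation. On ordinary forms the same operation is a Jacobian determinant of Hecke eigenvalues at the point $\rho\oplus1$, and we identify that Jacobian with the $\mathcal L$-invariant.

We use the endoscopic classification [Ar, Ta]. Its remaining inputs are supplied by [AGIKMS] and the preprint [HD]. We also use temperedness and local–global compatibility for polarizable regular algebraic cuspidal representations [Ca].

## 2. Preliminaries

**Lemma 1.** *The packet of $\mathrm{Sp}_{2n}(F_{\mathfrak p})$ with parameter $\Pi_{\mathfrak p}\otimes\chi_{\mathfrak p}$ has one member, which embeds in the normalized principal series $\operatorname{Ind}(\alpha_1\chi_{\mathfrak p},\dots,\alpha_n\chi_{\mathfrak p})$. If $\chi_{\mathfrak p}=1$, the packet of split $\mathrm{SO}_{2n+2}(F_{\mathfrak p})$ with parameter $\Pi_{\mathfrak p}\boxplus1$ has one member, which embeds in $\operatorname{Ind}(\alpha_1,\dots,\alpha_n,1)$.*

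*Proof.* Define the slope of a character as the valuation of its value at $p$, and put $d=[F_{\mathfrak p}:\mathbb Q_p]$. Along the list $\alpha_1,\dots,\alpha_n,\chi_{\mathfrak p},\alpha_n^{-1},\dots,\alpha_1^{-1}$ the slope increases by at least $d$ at each step. The character $|\cdot|$ has slope $-d$. So each segment of the tempered representation $\Pi_{\mathfrak p}$ consists of consecutive terms, and only the middle segment is self-dual.

Both component groups are therefore trivial. The unique member is induced from the twisted Steinberg representations of the segments to the left of the middle one, in order, and the Steinberg representation of a smaller group of the same type. For $\mathrm{SO}_2$ the latter means the trivial character. This induced representation embeds as stated. ∎

### 2.1 Abelian $p$-adic $L$-functions

A bounded sequence in $\Lambda$ that converges at almost all finite order characters converges coefficientwise, as a sequence of power series. Indeed, after multiplication by $\gamma^{p^m}-1$, for a generator $\gamma$ of $\Gamma$ and large $m$, it converges on locally constant functions and hence on continuous ones. Likewise, an element of $\Lambda$ that vanishes at almost all finite order characters is zero.

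By Deligne–Ribet [DR], each totally odd quadratic character $\epsilon$ has a $p$-adic $L$-function $\zeta_\epsilon$ with $\zeta_\epsilon(\eta)=L^{(p)}(0,\epsilon\eta^{-1})$. There is one $g_0\in\Lambda$, nonzero at all finite order characters, such that the $g_0\zeta_\epsilon$ form a bounded subset of $\Lambda$. To see this, use a square as the smoothing element, so that $\epsilon$ is trivial on it.

Suppose that all $\mathfrak p$ split in the CM field of $\epsilon$, and choose a prime above each. Let $u_1,\dots,u_e$ be independent $p$-units of relative norm one, and put
$$\mathcal R(\epsilon)=\det(\ell_{\mathfrak p}(u_i))/\det(o_{\mathfrak p}(u_i)).$$
The Gross–Stark formula [DKV, Theorem 1], together with the lower bound on the order of vanishing recalled there, says
$$\zeta_\epsilon(\langle\cdot\rangle^{1-s})=\mathcal R(\epsilon)L(0,\epsilon)(s-1)^e+O((s-1)^{e+1}).\tag{2}$$

### 2.2 A cohomological operation

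Let $E/\mathbb Q_p$ be a large finite extension; $C(\cdot)$ denotes continuous $E$-valued functions. Put
$$A=F_p^\times,\qquad A^0=O_p^\times,\qquad A^1=A^0\cap\bigcap_{\mathfrak p}\ker\ell_{\mathfrak p},\qquad\Delta=A^0/A^1\cong\mathbb Z_p^e.$$
Call a Banach representation $M$ of $A/A^1$ *acyclic* if, as a representation of $\Delta$, it is a direct summand of $C(\Delta,\mathcal B)$ for some Banach space $\mathcal B$. An example is $C(Z)$, where $Z$ is a profinite $A/A^1$-space on which $\Delta$ acts freely.

**Lemma 2.** *There are maps $\partial:M^A\to(M^{A^0})_A$, natural in the acyclic module $M$, with the following property. Let $v\in M^A$. Suppose that there are $v_{\mathfrak q}\in M$ with*
$$(a-1)v_{\mathfrak q}=\mu_{\mathfrak q}^{\mathcal L}(a)\,v\qquad(a\in A,\ \mathfrak q\mid p).\tag{3}$$
*Then $\partial v$ is the class of $\det\mathcal L\cdot v$.*

*Proof.* Let $C^0\cong\mathbb Z^e$ be generated by a $\mathbb Z_p$-basis of $\Delta$. Let $C^1\cong\mathbb Z^{2e}$ be generated by $C^0$ and uniformizers $\varpi_{\mathfrak p}$. We use the cohomology of these discrete groups. By Mahler's theorem and the Koszul complex, $H^i(C^0,M)=0$ for $i>0$. Hence
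$$H^e(C^1,M)=H^e(C^1/C^0,M^{A^0})\cong(M^{A^0})_A.$$
Normalize the last isomorphism so that $(\bigwedge o_{\mathfrak p})\cup v$ corresponds to the class of $v$. Define $\partial v=(\bigwedge\ell_{\mathfrak p})\cup v$.

By (3), $\mu^{\mathcal L}_{\mathfrak q}\cup v=0$ for all $\mathfrak q$. In the exterior algebra $H^*(C^1,E)$ we have $\bigwedge\ell_{\mathfrak p}\equiv\det\mathcal L\cdot\bigwedge o_{\mathfrak p}$ modulo the $\mu_{\mathfrak q}^{\mathcal L}$. ∎

The use of these cup products to treat zeros of higher order goes back to Spiess [Sp].

## 3. The $p$-adic $L$-function

This section uses only (Crit) and (Ord). The construction follows Böcherer–Schmidt [BS] and Liu [L1]. We give it in the form needed later.

### 3.1 Eisenstein series

Let $G=\mathrm{Sp}_{2n}$, with the usual embedding $G\times G\subset\mathbb G=\mathrm{Sp}_{4n}$. Write $m(a),u(b),\bar u(b)$ for the standard Levi, upper unipotent and lower unipotent elements.

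Every member $\pi$ of the global packet of $G$ with the cuspidal parameter $\Pi\otimes\chi$ is automorphic and cuspidal [Ar]. Take $\pi_\infty$ to be the holomorphic discrete series of weight $\kappa_{\tau,j}=h_{\tau,j}+j$. Let $W$ be the polynomial representation of $\operatorname{Res}_{F/\mathbb Q}\mathrm{GL}_n$ of highest weight $(\kappa_{\tau,j}-n-1)$. By Lemma 1, the Siegel Jacquet module gives a surjection
$$\mathrm{jac}:\pi_p\to\pi_0\otimes|\det|^{(n+1)/2},$$
where $\pi_0$ is an irreducible representation of $\mathrm{GL}_n(F_p)$ with cuspidal support $(\alpha_j\chi_p)$.

Write symmetric $2n\times2n$ matrices as
$$T=[T_1,T_0,T_2]=\begin{pmatrix}T_1&T_0/2\\{}^tT_0/2&T_2\end{pmatrix}.$$
Put $J=1+p^cM_n(O_p)$, $\mathfrak S=p^c\mathrm{Sym}_n(O_p)$ and $\mathfrak T=[\mathfrak S,J,\mathfrak S]$. Take $c$ so large that $\pi_0^J\neq0$, that $\chi_p(\det J)=1$, and that every $T\in\mathfrak T$ is $\mathrm{GL}_{2n}(O_p)$-equivalent to $[0,1,0]$.

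Let $\mathfrak T^+$ be the set of totally positive $F$-rational elements of $\mathfrak T$. For rational $T\in\mathfrak T$ put $\epsilon_T=\chi\cdot(\,\cdot\,,(-1)^n\det T)$. Then $\epsilon_{T,p}=\chi_p$, and $\epsilon_T$ is totally odd if $T\in\mathfrak T^+$.

Define a section $f_\eta$ of the normalized Siegel principal series $I(s,\chi\eta)$ of $\mathbb G$ as follows.

* At infinity, take the standard section of scalar weight $n+1$.
* Away from $p\infty$, fix a vector $f^p\in I(\frac12,\chi)$. Take the section with the same restriction to the standard maximal compact subgroup.
* At $p$, take the section supported on the big cell with
$$f_{\eta,p}\begin{pmatrix}*&*\\C&D\end{pmatrix}=\chi\eta(\det C)^{-1}|\det C|^{-s-n-\frac12}\int_{\mathfrak T}\eta_p(\det T_0)\,\psi(\operatorname{tr}TC^{-1}D)\,dT.$$

Let $S$ be a finite set of finite places, containing those above $2p$, outside which all data are unramified. Let $E_\eta$ be the value at $s=\frac12$ of the Eisenstein series of $f_\eta$, multiplied by $L^S(n+1,\chi\eta)\prod_{j=1}^nL^S(2j,\eta^2)$. For $T\in\mathfrak T^+$ let $a(T,\eta)$ be its $T$-th Fourier coefficient.

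Call $\eta$ *good* if $\chi_{\mathfrak p}\eta_{\mathfrak p}\ne1$ for all $\mathfrak p$. Almost all $\eta$ are good. Call $\eta$ *admissible* if $E_\eta$ is the holomorphic form $\sum_{T\in\mathfrak T^+}a(T,\eta)q^T$ and its coefficients are $p$-adically bounded.

**Lemma 3.** *The Eisenstein series has no pole at $s=\frac12$, and good characters are admissible. There are $b_T\in\overline{\mathbb Q}_p[\Gamma]$, bounded as $T$ varies in $\mathfrak T^+$, such that for all $\eta$*
$$a(T,\eta)=b_T(\eta)\lim_{s\to1}\gamma_p(s,\chi\eta)\,L^{(p)}(1-s,\epsilon_T\eta^{-1}).\tag{4}$$

*Proof.* At a point with trivial $p$-component only the big cell contributes. So each Fourier coefficient is a product of local Whittaker integrals, and the factor at $p$ is $\eta_p(\det T_0)1_{\mathfrak T}(T)$. In particular only nonsingular $T$ occur. The other factors are as follows.

* At infinity and $s=\frac12$, the factor is a constant times $N_{F/\mathbb Q}(\det T)^{1/2}q^T$ for totally positive $T$, and zero otherwise [S1].
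* At $v\in S$ with $v\nmid p$, the integral stabilizes on a compact open subgroup [Ka]. At $s=\frac12$ it is therefore a Laurent polynomial in $\eta(\varpi_v)$. Its coefficients are sums of values of $f^p$ times roots of unity and powers of $q_v^{1/2}$, so they are $p$-adically bounded.
* Outside $S$, the normalized product is $L^S(s+\frac12,\epsilon_T\eta)$ times finitely many integral polynomials in $\chi\eta(\varpi_v)q_v^{-s-n-1/2}$ [S2, §§13–14].

The $L$-function has at most a simple pole. It has none if $T$ is totally positive or $\eta$ is good. In the remaining case the pole is cancelled by the archimedean zero. By weak approximation at $p$, the Eisenstein series has no pole, and for good $\eta$ it has the stated expansion.

Now apply the functional equation to $L^{(p)}(s,\epsilon_T\eta)$. At a finite place $v\nmid p$, the $\varepsilon$-factor at $s=1$ is a $p$-adic unit times a power of $\eta(\varpi_v)$. This gives (4). Boundedness for good $\eta$ follows from §2.1. ∎

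### 3.2 The pull-back formula

For a tuple $z$ of vectors in a quadratic space, write $Q(z)=\frac12((z_i,z_j))$. Let $R(T)\in W\otimes W$ be Ibukiyama's polynomial [Ib]. It is $\mathrm{GL}_n\times\mathrm{GL}_n$-equivariant, and at each real place $R(Q(x,y))$ is pluriharmonic in $x$ and in $y\in(\mathbb R^{2n+2})^n$.

Multiplying the $T$-th coefficient of $E_\eta$ by $R(T)$ and restricting to $G\times G$ gives a holomorphic form of weight $(\kappa,\kappa)$. Adelically, this replaces the archimedean section by the Siegel–Weil section of $R(Q(z))$ times the Gaussian. The doubling integral of that section against $\pi_\infty$ is nonzero [L2], and it does not depend on $\eta$.

Choose a coordinate $\lambda'$ of a Fourier coefficient in the second variable, of index $\beta'$. Applying it gives a form $\mathbf E_\eta$ on $G$. The holomorphic weight $\kappa$ forms in $\pi$ make up a copy of $\pi_f^p\otimes\pi_p$. Let $\lambda$ be the Petersson projection to $\pi$, followed by $1\otimes\mathrm{jac}$, followed by a linear functional.

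The local doubling operators are
$$Z_v(f)=\int_{G(F_v)}f\big(\delta\cdot(g,1)\big)\pi_v(g^{-1})\,dg,\qquad\delta=\bar u\begin{pmatrix}0&1\\1&0\end{pmatrix}.$$
They converge at $s=\frac12$ because $\pi_v$ is tempered. At finite places they are rational in $q_v^{-s}$, and nonzero for a suitable $f$ [PSR, Ya].

**Lemma 4.** *For admissible $\eta$,*
$$\lambda(\mathbf E_\eta)=\mathsf z(\eta)\prod_{\mathfrak p,j}\gamma(1,\alpha_j\eta_{\mathfrak p})^{-1}\cdot L^{(p)}(1,\Pi\otimes\eta).\tag{5}$$
*Here $\mathsf z$ is a quotient of elements of $\overline{\mathbb Q}_p[\Gamma]$ and is regular at all finite order characters. If $f^p$ is a pure tensor and $Z_v(f_{\eta_0,v})\ne0$ at $s=\frac12$ for all $v\nmid p\infty$, then $\lambda,\lambda'$ can be chosen with $\mathsf z(\eta_0)\ne0$.*

*Proof.* By the doubling identity [PSR], the $\pi$-component of the restricted series is the tensor
$$L^S(1,\Pi\otimes\eta)\bigotimes_{v\in S\cup\infty}Z_v\in\pi\otimes\pi^\vee,$$
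with spherical vectors outside $S$. We compute at $p$, reducing to a Godement–Jacquet integral as in [EHLS].

For $g=\bar u(y)m(a)u(x)$, the matrix $\delta\cdot(g,1)$ has
$$\det C=(-1)^n\det a,\qquad C^{-1}D=\begin{pmatrix}x&a^{-1}\\{}^ta^{-1}&-y\end{pmatrix}.$$
The Haar measure is $|\det a|^{n+1}dy\,d^\times a\,dx$. Put $\Psi(b)=\int_J\eta_p(\det T_0)\psi(\operatorname{tr}T_0{}^tb)\,dT_0$. Let $\mathrm{Av}$ be the average over $\bar u(\mathfrak S^\vee)$, where $\mathfrak S^\vee$ is the dual lattice. Substituting $b=a^{-1}$ gives, up to a nonzero constant independent of $\eta$,
$$\mathrm{jac}\circ Z_p=\Big(\int\Psi(b)\,\chi\eta(\det b)|\det b|^{s+n/2}\pi_0(b)\,d^\times b\Big)\circ\mathrm{jac}\circ\mathrm{Av}.$$
We may apply $\mathrm{jac}$ term by term for large $\operatorname{Re}s$. Indeed, the part of the integrand with $|\det a|$ fixed has compact support, and it is invariant under an open subgroup independent of $|\det a|$.

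By the Godement–Jacquet functional equation, the bracket is a constant times $\gamma(s+\frac12,\pi_0\otimes\chi\eta)^{-1}$ times the projector onto $\pi_0^J$. The constants do not depend on $\eta$, because $\eta_p(-1)=1$. The map $\mathrm{jac}\circ\mathrm{Av}$ is surjective, since any vector becomes $\bar u(\mathfrak S^\vee)$-invariant after translation by a central element of the Levi.

So at $s=\frac12$ the operator $\mathrm{jac}\circ Z_p$ is $\prod\gamma(1,\alpha_j\eta_{\mathfrak p})^{-1}$ times a fixed nonzero operator. The remaining places of $S$ contribute rational functions of the $\eta(\varpi_v)$, without poles at roots of unity. This proves (5). The last assertion holds because Fourier coefficients separate holomorphic forms on $G$, by strong approximation. ∎

We may assume $\beta'\in\mathfrak S$, since otherwise $\mathbf E_\eta=0$ for all good $\eta$ and $\mathsf z=0$.

### 3.3 The limit formula

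Let $K_G^p$ be an open subgroup of the standard maximal compact subgroup of $G(\mathbb A_f^p)$ such that $K^p_G\times K_G^p$ fixes $f^p$. Fix a power $\mathbf p>1$ of $p^2$ with $m(\mathbf p)\in K^p_G$. **All limits in $r$ are taken along the factorials.**

**Lemma 5.** *There are finitely many totally positive $\beta\in\mathfrak S$, and linear combinations $R_\beta$ of the coordinates of $R$, with the following property. For a function $w$ on $\mathfrak T^+$ put*
$$\Sigma_r(w)=\sum_\beta\ \sum_{T=[\mathbf p^{2r}\beta,\,T_0,\,\mathbf p^{2r}\beta']\in\mathfrak T^+}R_\beta(T)\,w(T).$$
*Then $\lambda(\mathbf E_\eta)=\lim_r\Sigma_r(a(\cdot,\eta))$ for every $f^p$ fixed by $K_G^p\times K_G^p$ and every admissible $\eta$.*

*Proof.* At $p$, the form $\mathbf E_\eta$ is fixed by $m(J)u(\mathfrak S^\vee)$. Let $\mathbf U$ be the operator that replaces the coefficient of index $\beta\in\mathfrak S$ by that of index $\mathbf p^2\beta$. It equals $\mathbf p^{\sum\kappa_{\tau,j}}$ times translation by $m(\mathbf p)_p$, followed by averaging over $u(\mathfrak S^\vee)$. Since
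$$\sum\kappa_{\tau,j}=\sum h_{\tau,j}+[F:\mathbb Q]\,n(n+1)/2,$$
(Ord) shows that $\lambda\circ\mathbf U$ is a $p$-adic unit times $\lambda$.

The forms $\mathbf U^i\mathbf E_\eta$ span a finite-dimensional space and have uniformly bounded coefficients. So $\mathbf U^{2r}\mathbf E_\eta$ tends to the ordinary projection of $\mathbf E_\eta$, on which $\lambda$ has the same value. As $\mathbf U$ lowers the level at $p$, this projection lies in a finite-dimensional space independent of $\eta$ and $f^p$. On that space $\lambda$ is a finite combination of Fourier coefficients.

This gives the formula with $T=[\mathbf p^{4r}\beta,T_0,\beta']$. Finally, $R(T)$ and $a(T,\eta)$ are unchanged by $[\mathbf p^2T_1,T_0,T_2]\mapsto[T_1,T_0,\mathbf p^2T_2]$ for $T_1,T_2\in\mathfrak S$. For $R$ this is equivariance. For $a$ it follows from the product formula and $m(\mathbf p)\in K_G^p$. ∎

**Proposition 6.** *There is a unique $\mathscr L_p(\Pi)$ satisfying (1). For all data as above,*
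$$\mathsf z\cdot\mathscr L_p(\Pi)=\lim_r\Sigma_r(T\mapsto b_T\zeta_{\epsilon_T})\tag{6}$$
*coefficientwise.*

*Proof.* The sequence on the right is bounded after multiplication by $g_0$. By Lemmas 3–5, at a good $\eta$ it tends to $\mathsf z(\eta)\mathcal E(1,\eta)L^{(p)}(1,\Pi\otimes\eta)$. The same is true at other $\eta$, where both sides vanish. By §2.1 the sequence converges. If $\mathsf z\ne0$, the limit divided by $\mathsf z$ satisfies (1) at almost all $\eta$, so it is independent of all choices. For any given $\eta_0$ we can arrange $\mathsf z(\eta_0)\ne0$ by Lemma 4. ∎

## 4. The Siegel–Weil formula

In §§4–7 we assume the hypotheses of Theorem A, and also that **$[F:\mathbb Q]$ is even**.

Take the sum of $n$ hyperbolic planes and the norm form of the quadratic algebra of $\chi$. By (Crit), this space has positive determinant and the same signature at all real places. The number of real places is even, so there is a totally positive definite space $V$ with the same finite completions. It has dimension $2n+2$ and character $\chi$. The group $H=\mathrm{SO}(V)$ is quasi-split at all finite places and split above $p$.

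Write $V_p=\langle\mathbf e\rangle\oplus V_0\oplus\langle\mathbf f\rangle$, where $\mathbf e,\mathbf f\in V_p^n$ are dual isotropic frames and $V_0$ is a hyperbolic plane. Let $\mathcal V$ be the corresponding standard self-dual lattice, with stabilizer $H(O_p)$. Identify $\mathrm{SO}(V_0)$ with $A=F_p^\times$.

For $v\nmid p\infty$, some member $\pi_v$ of the local packet has a nonzero theta lift to $\mathrm O(V_v)$ [GI, Appendix C]. Equivalently, $Z_v$ is nonzero at $s=\frac12$ on the Siegel–Weil sections of $V_v$ [GQT, §11]. Choose $\pi$ in this way, spherical at almost all places.

By Lemma 4, there are Schwartz functions $\varphi,\varphi'$ on $V(\mathbb A_f^p)^n$ and functionals $\lambda,\lambda'$ such that the Siegel–Weil section $f^p$ of $\varphi\otimes\varphi'$ has $\mathsf z(\mathbf 1)\neq0$. Choose $K_G^p$ to fix $\varphi$ and $\varphi'$ in the Weil representation.

From now on $\varphi'$, $\lambda$, $\lambda'$ and $\Sigma_r$ are fixed. We let $\phi$ denote any $K_G^p$-fixed Schwartz function, such as $\varphi$. Note that $\phi(\mathbf px)=\phi(x)$. For $T\in\mathfrak T^+$ put
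$$\Theta_\phi(T)=\int_{H(F)\backslash H(\mathbb A_f)}\ \sum_{z\in V^{2n},\,Q(z)=T}(\phi\otimes\varphi')((h^p)^{-1}z)\,1_{\mathcal V^{2n}}(h_p^{-1}z)\,dh.$$
The measure gives rational volumes, and $H(O_p)$ has volume $1$. For each $z$ in this sum, the plane $z^\perp$ has character $\epsilon_T$.

**Lemma 7.** *If $f^p$ is the section of $\phi\otimes\varphi'$, then $\eta=\mathbf 1$ is admissible and $a(T,\mathbf 1)=C_S\,\Theta_\phi(T)$. The constant $C_S\neq0$ is independent of $T$ and $\phi$.*

*Proof.* Put $\varphi_p(z)=1_{\mathcal V^{2n}}(z)1_{\mathfrak T}(Q(z))$. Its pushforward under $Q$ is a positive multiple of $1_{\mathfrak T}$, because $\mathfrak T$ lies in one $\mathrm{GL}_{2n}(O_p)$-orbit. So its Siegel–Weil section is a nonzero multiple of $f_{\mathbf 1,p}$ at $s=\frac12$, first on the big cell and then everywhere.

The anisotropic Siegel–Weil formula [KR] identifies the theta integral with the value of the Eisenstein series of the standard section. Our section at $p$ is not standard. However, the nonsingular Fourier coefficients depend only on its value at $s=\frac12$, since the product of the other factors has no pole by the proof of Lemma 3. The singular coefficients of $E_{\mathbf 1}$ and of the theta integral both vanish. Hence the two forms are proportional.

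By Witt's theorem, integration over $\mathrm{SO}(V)$ and over $\mathrm O(V)$ gives the same nonsingular coefficients up to a constant. They are visibly $p$-adically bounded. ∎

Thus $\mathcal F(\phi)=\lim_r\Sigma_r(\Theta_\phi)$ exists. It is a nonzero multiple of $\lambda(\mathbf E_{\mathbf 1})$, and $\mathcal F(\varphi)\ne0$.

## 5. Ordinary forms on $H$

Choose $K^p\subset H(\mathbb A_f^p)$ fixing $\varphi$ and $\varphi'$, so small that $H(F)$ meets every conjugate of $K^pH(O_p)$ trivially. Put $X=H(F)\backslash H(\mathbb A_f)/K^p$. This is a profinite set on which $H(O_p)$ acts freely. Let $\mathcal H$ be the Hecke algebra of $(H(\mathbb A_f^p),K^p)$.

Let $P$ be the stabilizer of $\langle\mathbf e\rangle$ and $N$ its unipotent radical. Put $N^0=N\cap H(O_p)$. The Levi subgroup is $\mathrm{GL}_n(F_p)\times A$, where $b\in\mathrm{GL}_n(F_p)$ sends $\mathbf e$ to $\mathbf eb$. Let $t$ be the scalar $\mathbf p\in\mathrm{GL}_n(F_p)$. For $l$ in the Levi with $lN^0l^{-1}\subset N^0$, define on $C(X/N^0)$
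$$U_l\xi(h)=\sum_{u\in N^0/lN^0l^{-1}}\xi(hul).$$
The operators $U_t^r$ converge pointwise to the ordinary projector $e_P$. On $\mathcal M=e_PC(X/N^0)$ the $U_l$ extend to an action of the Levi [Em].

For an open $J'\subset\mathrm{GL}_n(O_p)$, let $\mathcal N_{J'}$ be the $W|_{J'}$-isotypic part of $\mathcal M^{A^1}$. It is acyclic, because $J'\times\Delta$ acts freely on $X/N^0A^1$ and commutes with $e_P$. Put $\mathcal N=\bigcup\mathcal N_{J'}$.

Hida's control theorem says that ordinary vectors of dominant locally algebraic weight are classical; see [BD, §4] for the parabolic form. Up to the modulus character of $P$, which is trivial on $A$, it gives
$$\mathcal N^{A^0}=\bigoplus_\sigma(\sigma_f^p)^{K^p}\otimes\big((\sigma_p)_N^{\rm ord}\big)^{A^0}\otimes W.\tag{7}$$
The sum is over automorphic representations of $H$ of weight $(\kappa_{\tau,j}-n-1;0)$, with multiplicity. The superscript "ord" denotes the part of the Jacquet module on which $U_t$ has unit eigenvalues. In particular $\mathcal N_{J'}^{A^0}$ is a finite-dimensional semisimple $\mathcal H$-module.

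Enlarge $S$ so that $K^p,\varphi,\varphi'$ are unramified outside it. The spherical Hecke algebra of $\mathrm O(V)$ outside $S$ is a central subalgebra of $\mathcal H$. Let $\mathfrak m$ be its maximal ideal attached to $\Pi\boxplus1$.

**Lemma 8.** *The $\mathfrak m$-part of (7) is a direct sum of absolutely irreducible $\mathcal H\times\mathrm{GL}_n(F_p)$-modules $\mathcal N(\sigma)$, on which $A$ acts trivially. The $\mathcal H$-modules $(\sigma_f^p)^{K^p}$ that occur are pairwise non-isomorphic. Each $\sigma_p$ has a one-dimensional Borel-ordinary part.*

*Proof.* Taïbi's multiplicity formula [Ta] applies to $H$. The parameter $\Pi\boxplus1$ is tempered and has a summand of odd dimension, so each member of its packet occurs at most once. The component $\sigma_\infty$ is fixed, and so is $\sigma_p$ by Lemma 1. Hence $\sigma_f^p$ determines $\sigma$.

The character $(\alpha_1,\dots,\alpha_n,1)$ is regular for the Weyl group of $\mathrm{SO}_{2n+2}$. By the slopes in Lemma 1, a Weyl conjugate of it is $P$-ordinary exactly when it is obtained by permuting $\alpha_1,\dots,\alpha_n$. It is Borel-ordinary only for the identity permutation, and that exponent occurs in $\sigma_p$.

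Let $\sigma_0\boxtimes1$ be an irreducible ordinary quotient of the normalized Jacquet module. Then $\sigma_p\subset\operatorname{Ind}_P(\sigma_0\boxtimes1)$. By the geometric lemma, the ordinary part of the Jacquet module of this induced representation is just $\sigma_0\boxtimes1$. ∎

**Lemma 9.** *For each such $\sigma$ there is a matrix $\mathcal L(\sigma)$ with the following property. Every $v\in\mathcal N(\sigma)\cap\mathcal N_{J'}$ satisfies (3) with $\mathcal L=\mathcal L(\sigma)$, for some $v_{\mathfrak q}\in\mathcal N_{J'}$ killed by a power of $\mathfrak m$.*

*Proof.* By acyclicity there is $v_{\mathfrak q}$ with $(a-1)v_{\mathfrak q}=\ell_{\mathfrak q}(a)v$ for $a\in A^0$. It lies in the finite-dimensional subspace killed by the square of the augmentation ideal of $\Delta$. So we may project it to the generalized $\mathfrak m$-eigenspace.

It is then unique modulo $\bigoplus_\sigma\mathcal N(\sigma)$, on which $A$ acts trivially. Therefore
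$$v\longmapsto\ell_{\mathfrak q}(\varpi_{\mathfrak p})v-(\varpi_{\mathfrak p}-1)v_{\mathfrak q}$$
is a well-defined endomorphism of $\bigoplus_\sigma\mathcal N(\sigma)$. It commutes with $\mathcal H$ and $\mathrm{GL}_n(F_p)$. By Lemma 8 it acts on $\mathcal N(\sigma)$ by a scalar, which we take as $\mathcal L(\sigma)_{\mathfrak p\mathfrak q}$. ∎

## 6. Averaging Gross regulators

### 6.1 The regulator function

Call $h\in H(\mathbb A_f)$ *toric of type $\epsilon$* if $h_pV_0$ is the completion of a rational plane in $V$ of character $\epsilon$. The special orthogonal group of this plane is the norm one torus of the CM field of $\epsilon$. Conjugation by $h_p$ identifies its $F_p$-points with $A$.

A torsion-free subgroup $\mathcal U$ of finite index in its $p$-units fixes the image of $h$ in $X$. The valuations embed $\mathcal U$ in $\mathbb Z^e$ with finite index. So for $\xi\in C(X/A^0)$, the function $a\mapsto\xi(ha)$ factors through a finite group. We call its average the *mean of $\xi$ at $h$*.

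**Lemma 10.** *Let $\xi_0\in C(X/JA^0)$ represent $\partial1$ for the acyclic module $C(X/JA^1)$. Then $\xi_0$ has mean $\mathcal R(\epsilon)$ at every toric point of type $\epsilon$.*

*Proof.* Restriction to the orbit is an $A$-map to the acyclic module $M=C(A/A^1\mathcal U)$. The mean identifies $(M^{A^0})_A$ with $E$. There is a unique matrix $\mathcal L$ for which all $\mu^{\mathcal L}_{\mathfrak q}$ vanish on $\mathcal U$, and $\det\mathcal L=\mathcal R(\epsilon)$. Apply Lemma 2 with $v=1$ and $v_{\mathfrak q}=\mu_{\mathfrak q}^{\mathcal L}\in M$. ∎

### 6.2 A Poincaré series

For $x,y\in V_p^n$ write $(x,y)=((x_i,y_j))$. Suppose that $b=(\mathbf e,x)$ is invertible, and put $x^\circ=\mathbf fb+\mathbf e\,{}^tb^{-1}Q(x)$. There is a unique $\mathsf n(x)\in N$ with
$$x=\mathsf n(x)x^\circ.$$
Indeed, an element of $N$ sends $\mathbf f$ to $\mathbf f+w+\mathbf eC$, where $w\in V_0^n$ and the antisymmetric part of $C$ are arbitrary and determine the element. The map $\mathsf n$ is continuous, and $A$ fixes $x^\circ$. If $b\in J$ and $Q(x)\in\mathfrak S$, then $x\in\mathcal V^n$ if and only if $\mathsf n(x)\in N^0$.

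Put $\Phi_\beta(x)=1_{\mathcal V^n}(x)\,1_J((x,\mathbf e))\,R_\beta([0,(x,\mathbf e),0])$. For $\xi\in C(X/JA^1)$ define $\mathcal P_\phi\xi\in C(X/N^0)$ by
$$\mathcal P_\phi\xi(h)=\sum_\beta\sum_{x\in V^n,\,Q(x)=\beta}\phi((h^p)^{-1}x)\,\Phi_\beta(h_p^{-1}x)\,\xi\big(h\,\mathsf n(h_p^{-1}x)\big).$$
For $a\in A$ and $r$ so large that $l=t^ra$ contracts $N^0$, we have
$$U_l\mathcal P_\phi\xi(h)=\sum_\beta\sum_{Q(x)=\mathbf p^{2r}\beta}\phi((h^p)^{-1}x)\,\Phi_\beta(h_p^{-1}x)\,\xi\big(h\,\mathsf n(h_p^{-1}x)\,t^ra\big).\tag{8}$$

To prove this, let $\mathcal C_\beta$ be the compact set of $x^\circ$ with $Q(x^\circ)=\beta$ and $(x^\circ,\mathbf e)\in J$. A term on the left has $h_p^{-1}x=u(lu'l^{-1})t^rx_0$, with $u\in N^0/lN^0l^{-1}$, $u'\in N^0$ and $x_0\in\mathcal C_\beta$. The product $u(lu'l^{-1})$ runs once through $N^0$. The map $x_0\mapsto\mathbf p^rt^rx_0$ is a bijection $\mathcal C_\beta\to\mathcal C_{\mathbf p^{2r}\beta}$ that preserves $(x_0,\mathbf e)$. Replacing $x$ by $\mathbf p^rx$ gives (8).

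By (8), $U_{t^ra}\mathcal P_\phi\xi=U_{t^r}\mathcal P_\phi(a\xi)$. Moreover $T_0\mapsto R_\beta([0,T_0,0])$ is a sum of matrix coefficients of $W$, and $\xi$ is $J$-invariant. Hence
$$e_P\mathcal P_\phi:C(X/JA^1)\to\mathcal N_J\quad\text{is $A$-equivariant.}\tag{9}$$
For $g\in H(\mathbb A_f^p)$ we also have $g\mathcal P_\phi\xi=\mathcal P_{g\phi}(g\xi)$, after shrinking $K^p$.

**Lemma 11.** *Let $(\phi_i,\xi_i)$ be finitely many pairs of some common tame level, with $\xi_i$ invariant under $JA^0$. Suppose that $\xi_i$ has mean $w_i(\epsilon)$ at every toric point of type $\epsilon$. If $\sum_ie_P\mathcal P_{\phi_i}\xi_i=0$, then*
$$\lim_r\sum_i\Sigma_r\big(T\mapsto\Theta_{\phi_i}(T)\,w_i(\epsilon_T)\big)=0.$$

*Proof.* Write $K^p$ for the common level. For $k\ge c$ let $K_k=\{g\in H(O_p):g\mathbf e\equiv\mathbf e\bmod p^k\}$, and choose representatives $h$ of $X/K_k$. For $\Xi\in C(X/N^0)$ put
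$$I_{r,k}(\Xi)=\operatorname{vol}(K^p)\sum_h\ \sum_{\substack{Q(y)=\mathbf p^{2r}\beta'\\h_p^{-1}y\in\mathbf e+p^k\mathcal V^n}}\varphi'((h^p)^{-1}y)\cdot U_t^r\Xi(h).$$
By the ultrametric inequality, $|I_{r,k}(\Xi)|\le C\|U_t^r\Xi\|$ with $C$ independent of $r$ and $k$. This bound tends to $0$ if $e_P\Xi=0$. So it suffices to prove, for one pair $(\phi,\xi)$ with mean $w$, that
$$\lim_{k\to\infty}\limsup_r\big|I_{r,k}(\mathcal P_\phi\xi)-\Sigma_r(\Theta_\phi w)\big|=0.\tag{10}$$

*Step 1: indexing the terms.* Insert (8). The terms are indexed by pairs $(h,z)$ with $z=(x,y)$, $h_p^{-1}z\in\mathcal V^{2n}$ and $h_p^{-1}y\equiv\mathbf e\bmod p^k$. Since $(x,y)\equiv(h_p^{-1}x,\mathbf e)\bmod p^k$, the matrix $T=Q(z)$ runs over those in $\Sigma_r$. Also $\Phi_\beta(h_p^{-1}x)$ is uniformly close to $R_\beta(T)$ when $k$ and $r$ are large.

Take $r$ large in terms of $k$. By the implicit function theorem and compactness of $J$, each such $T$ equals $Q(z_T)$ for some $z_T=(x_T,y_T)\in(\mathcal V\cap V_0^\perp)^{2n}$ with $y_T\equiv\mathbf e\bmod p^k$.

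Any $z\in\mathcal V^{2n}$ with $Q(z)=T$ spans a unimodular sublattice whose complement is a hyperbolic plane. So these $z$ form the orbit $H(O_p)z_T$, with stabilizer $A^0$. Those with $y\equiv\mathbf e\bmod p^k$ form $K_kz_T$. Thus the terms of $\Theta_\phi(T)$, and the terms of $I_{r,k}$ belonging to $T$, are both indexed by the finite set
$$\mathcal Y_T=H(F)\backslash\big\{(z,h):z\in V^{2n},\ h_p^{-1}z=z_T,\ (\phi\otimes\varphi')((h^p)^{-1}z)\ne0\big\}/K^pA^0.$$

*Step 2: changing representatives.* We claim that replacing $h$ by $hg$, with $g\in K_k$, changes $\xi(h\,\mathsf n(h_p^{-1}x)t^r)$ by an amount that tends to $0$ with $k$, uniformly in all other data.

Put $x_1=h_p^{-1}x$, $x_2=g^{-1}x_1$ and $g_1=\mathsf n(x_1)^{-1}g\,\mathsf n(x_2)\in K_k$. The argument of $\xi$ is multiplied on the right by $g_2=t^{-r}g_1t^r$. Write $x_i^\circ=\mathbf p^rt^rc_i$ with $c_i\in\mathcal C_\beta$. Then $g_2c_2=c_1$.

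By the Iwahori factorization, $g_1=u_1s_1a$, where $u_1\in N^0$, $a\in A^0$, and $s_1\equiv1\bmod p^k$ lies in the opposite parabolic. Hence $g_2=u_2s_2a$ with $u_2\in N$ and $s_2\equiv1\bmod p^k$. The equation $s_2c_2=u_2^{-1}c_1$ gives $u_2^{-1}=\mathsf n(s_2c_2)$. This tends to $1$ uniformly as $k\to\infty$, because $\mathsf n=1$ on the compact set $\mathcal C_\beta$. The claim follows from the uniform continuity and $A^0$-invariance of $\xi$.

*Step 3: summing.* By the ultrametric inequality, the total error is at most the largest error in one term. So up to an error that tends to $0$ as in (10), $I_{r,k}(\mathcal P_\phi\xi)$ equals
$$\operatorname{vol}(K^p)\sum_{\beta,T}R_\beta(T)\sum_{(z,h)\in\mathcal Y_T}(\phi\otimes\varphi')((h^p)^{-1}z)\ \xi\big(h\,\mathsf n(x_T)t^r\big).$$
The group $A$ acts on $\mathcal Y_T$ and preserves the Schwartz factor. It fixes $x_T$, so it commutes with $\mathsf n(x_T)t^r$. The point $h\,\mathsf n(x_T)t^r$ is therefore toric, with plane $z^\perp$ of character $\epsilon_T$. Summing over each $A$-orbit replaces $\xi$ by $w(\epsilon_T)$. This proves (10). ∎

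### 6.3 The averaging formula

**Proposition 12.** *There are $\sigma$ as in Lemma 8 and a $K_G^p$-fixed $\phi$ such that $\mathcal F(\phi)\ne0$ and*
$$\lim_r\Sigma_r\big(T\mapsto\Theta_\phi(T)\mathcal R(\epsilon_T)\big)=\det\mathcal L(\sigma)\cdot\mathcal F(\phi).$$

*Proof.* By Lemma 11 with $\xi=1$, the number $\mathcal F(\phi)$ depends only on $e_P\mathcal P_\phi1$. The map $\phi\mapsto e_P\mathcal P_\phi1$ is $\mathcal H$-equivariant.

Choose $\mathsf T_\sigma\in\mathcal H$ projecting $\mathcal N_J^{A^0}$ onto its $\sigma$-part. Choose a spherical operator $\mathsf T\equiv1\bmod\mathfrak m$ projecting it onto its $\mathfrak m$-part. The unramified theta correspondence sends $\pi_v$ to the parameter $\Pi_v\boxplus1$, so the Eichler commutation relation [Ra] gives $\mathcal F(\mathsf T\varphi)=\mathcal F(\varphi)\ne0$. Also $\mathcal F(\mathsf T\varphi)=\sum_\sigma\mathcal F(\mathsf T_\sigma\varphi)$. Choose $\sigma$ such that $\phi=\mathsf T_\sigma\varphi$ has $\mathcal F(\phi)\ne0$.

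By (9), $\mathsf T_\sigma e_P\mathcal P_\varphi$ is an $A$-map of acyclic modules. It sends $1$ into $\mathcal N(\sigma)$. Put $\xi=\xi_0-\det\mathcal L(\sigma)$. By Lemmas 2 and 9, the vector $\mathsf T_\sigma e_P\mathcal P_\varphi\xi$ has zero image in $(\mathcal N_J^{A^0})_A$. This vector lies in the $\sigma$-part, which is a direct summand on which $A$ acts trivially. So it is zero.

Write $\mathsf T_\sigma=\sum c_ig_i$ on $K^p$-fixed vectors. Then $\sum_ie_P\mathcal P_{c_ig_i\varphi}(g_i\xi)=0$. By Lemma 10, each $g_i\xi$ has mean $\mathcal R(\epsilon)-\det\mathcal L(\sigma)$ at toric points of type $\epsilon$. Lemma 11 gives the result. ∎

## 7. Galois cohomology

**Proposition 13.** *For suitable bases of the lines $\mathrm{Fil}^0_{\mathfrak p}/\mathrm{Fil}^+_{\mathfrak p}$, the matrix $\mathcal L=\mathcal L(\sigma)$ is an $\mathcal L$-matrix of $\rho$.*

*Proof.* We deform $\rho\oplus1$ and extract extension classes, in the manner of Ribet.

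*Step 1: the ordinary family.* Let $\mathcal M_B$ be the Borel-ordinary part of $C(X)$. It is the ordinary part of $\mathcal M$ for the Borel subgroup of $\mathrm{GL}_n$. By Hida theory, its dual is finite projective over the Iwasawa algebra of the compact torus, with $p$ inverted. Let $\mathbb T$ be the reduced Hecke algebra generated over the integral Iwasawa algebra by the spherical operators and the torus.

For $j\le n+1$, let $\vartheta_j:F_p^\times\to\mathbb T^\times$ be the action of the $j$-th torus coordinate, multiplied by the $(n+1-j)$-th power of the cyclotomic character. Thus $\vartheta_{n+1}$ is the action of $A$. Put $\vartheta_{2n+3-j}=\vartheta_j^{-1}$. At a classical point with Jacquet exponent $(\alpha_j')$ and infinitesimal character $(h'_{\tau,j})$, we have $\vartheta_j=\alpha_j'\prod\tau^{h'_{\tau,j}}$.

Classical points for which the $h'_{\tau,n+1}$ and all gaps $h'_{\tau,j}-h'_{\tau,j+1}$ are large are Zariski dense. By [Ta], the parameter of such a point is a sum of self-dual cuspidal representations, each regular algebraic after a twist by $|\cdot|^{1/2}$. So the point has a self-dual Galois representation. At $\mathfrak p$ its semisimplified Weil–Deligne representation is $\bigoplus(\alpha_j')^{\pm1}$ [Ca, Mo]. Weak admissibility then makes it upper triangular with diagonal $(\vartheta_j)$ [T1, Theorem 2.4].

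By density we obtain a continuous self-dual pseudocharacter $\mathsf t:G_F\to\mathbb T$ of dimension $2n+2$. For $g\in G_F$ and $g_j\in G_{\mathfrak p}$ it satisfies
$$\mathsf t|_{G_{\mathfrak p}}=\sum_j\vartheta_j,\qquad\mathsf t\Big(g\prod_{j=1}^{2n+2}\big(g_j-\vartheta_j(g_j)\big)\Big)=0.\tag{11}$$

*Step 2: a smooth branch.* Fix $\nu\in(\mathbb Z\setminus\{0\})^e$. Put $\mu_\nu=\sum\nu_{\mathfrak q}\mu_{\mathfrak q}^{\mathcal L}$ and $\mathcal O=E[[Y]]$. Consider Borel-ordinary $\mathcal O$-adic forms on which $A^0$ acts by $\exp(Y\sum\nu_{\mathfrak q}\ell_{\mathfrak q})$, with the other weight characters fixed at those of $\sigma$. Let $D$ be the $\mathfrak m$-part of this module. It is finite free over $\mathcal O$.

By the control theorem and Lemma 8, $D/YD$ is a multiplicity-free sum of absolutely simple $\mathcal H$-modules. The algebra $\operatorname{End}_{\mathcal O\otimes\mathcal H}(D)$ is saturated in $\operatorname{End}_{\mathcal O}(D)$, so its reduction embeds in a product of copies of $E$. Lifting idempotents shows that it is a product of copies of $\mathcal O$. The factor through which it acts on $\sigma$ gives a homomorphism $\mathbb T\to\mathcal O$.

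Take a Borel-ordinary vector $v\in\mathcal N(\sigma)$, and put $v_\nu=\sum\nu_{\mathfrak q}v_{\mathfrak q}$ as in Lemma 9. The compact Borel subgroup of $\mathrm{GL}_n$ acts on $v$ by a character. Since $\mathrm{GL}_n(O_p)$ acts semisimply on $\mathcal N$, we may choose $v_\nu$ with the same character. After applying the ordinary projector, $v+Yv_\nu$ lies in $D/Y^2D$, and $A$ acts on it by $1+Y\mu_\nu$. Thus on our branch
$$\vartheta_{n+1}\equiv1+Y\mu_\nu\pmod{Y^2}.\tag{12}$$

*Step 3: a self-dual lattice.* Let $\tilde\rho$ be the semisimple representation with trace $\mathsf t$ over an algebraic closure of $\mathcal K=E((Y))$. Its reduction is $\rho\oplus1$. If it were reducible, it would have a self-dual one-dimensional constituent congruent to $1$, hence equal to $1$. But no $\vartheta_j$ is trivial on $G_{\mathfrak p}$, by (12) and (Ord). So $\tilde\rho$ is irreducible.

The $\vartheta_j$ are distinct on each $G_{\mathfrak p}$ and take values in $\mathcal K$, so $\tilde\rho$ is defined over $\mathcal K$. By irreducibility, the products in (11) vanish in $\tilde\rho$. Hence $\tilde\rho|_{G_{\mathfrak p}}$ is upper triangular with diagonal $(\vartheta_j)$ [ACC+, Lemma 6.2.11].

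The representation $\tilde\rho$ preserves a nondegenerate symmetric or alternating form. The first $n+1$ steps of a local flag span an isotropic subspace, so the discriminant has even valuation.

Take a stable lattice $M$ that is maximal subject to $M\subset M^\vee$. Then $YM^\vee\subset M$. For if $i\ge2$ were minimal with $Y^iM^\vee\subset M$, the lattice $M+Y^{i-1}M^\vee$ would be larger and still integral. The module $M^\vee/M$ has even dimension, and its constituents are among $\rho$ and $1$, which both have odd dimension. So $M^\vee=M$ or $M^\vee=Y^{-1}M$. After rescaling the form, $M$ is self-dual.

An irreducible submodule of $M/YM$ cannot be isotropic, since it would then occur twice. So $M/YM=\rho\perp E\bar w$, and the form is symmetric. Scale it to induce a fixed form on $\rho$. Enlarging $E$, arrange $(\bar w,\bar w)=1$.

*Step 4: the class.* Lift $\bar w$ to $w\in M$. The $\rho$-component of
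$$g\mapsto(gw-w)/Y\bmod Y$$
is a continuous cocycle, and its class $c_\nu$ does not depend on the lift. The class is unramified at $v\nmid p$, since purity gives $H^0(F_v,\rho(1))=0$ and hence $H^1=H^1_{\rm ur}$.

At $\mathfrak p$, let $M^+\subset M$ be the saturated rank $n$ step of the flag. It reduces to $\mathrm{Fil}^+_{\mathfrak p}$. The quotient $(M^+)^\perp/M^+$ is a hyperbolic plane. It has an isotropic basis $w_\pm$, with $(w_+,w_-)=\frac12$, on which $G_{\mathfrak p}$ acts by $\vartheta_{n+1}^{\pm1}$. Rescale this basis and choose the lift $w\in(M^+)^\perp$ so that $w$ maps to $w_++w_-$. By (12),
$$gw-w\equiv Y\mu_\nu(g)(w_+-w_-)\pmod{M^++Y^2M}.$$
The reduction of $w_+-w_-$ generates $\mathrm{Fil}^0_{\mathfrak p}/\mathrm{Fil}^+_{\mathfrak p}$ and has norm $-1$. It is therefore independent of $\nu$ up to sign.

Thus $c_\nu\in\mathcal S(\rho)$, and $\mathrm{loc}(c_\nu)$ equals $\mu_\nu$ up to a sign at each $\mathfrak p$. There are finitely many sign patterns, so one of them occurs for a set of $\nu$ spanning $\mathbb Q^e$. Absorb that pattern into the bases. Taking linear combinations shows that every $\mu^{\mathcal L}_{\mathfrak q}$ lies in the image of $\mathrm{loc}$. ∎

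## 8. Proofs of the main results

### Theorem A when $[F:\mathbb Q]$ is even

Take $\phi$ and $\sigma$ from Proposition 12, and let $f^p$ be the section of $\phi\otimes\varphi'$. Put
$$\gamma^*=\lim_{s\to1}\gamma_p(s,\mathbf 1)\prod_{\mathfrak p}(1-q_{\mathfrak p}^{s-1}).$$
By (4), $a(T,\mathbf 1)=b_T(\mathbf 1)\gamma^*L(0,\epsilon_T)$. So (2) gives
$$(b_T\zeta_{\epsilon_T})(\langle\cdot\rangle^{1-s})=(\gamma^*)^{-1}a(T,\mathbf 1)\,\mathcal R(\epsilon_T)\,(s-1)^e+O((s-1)^{e+1}).$$
Insert this in (6), and apply Lemma 7 and Proposition 12. We obtain
$$\mathsf z(\langle\cdot\rangle^{1-s})\,L_p(s,\Pi)=(\gamma^*)^{-1}\det\mathcal L(\sigma)\,\lambda(\mathbf E_{\mathbf 1})\,(s-1)^e+O((s-1)^{e+1}).$$
By (5), $(\gamma^*)^{-1}\lambda(\mathbf E_{\mathbf 1})=\mathsf z(\mathbf 1)\,\mathcal E^*L^{(p)}(1,\Pi)$. This is nonzero because $\mathcal F(\phi)\ne0$. Divide by $\mathsf z$ and apply Proposition 13.

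### Theorem A in general

Choose a totally real quadratic extension $F'/F$, with character $\omega$, that is inert at all $\mathfrak p$ and ramified at some finite place away from $p$. The base change $\Pi'$ satisfies the hypotheses of the theorem. Cuspidality and irreducibility persist because $2n+1$ is odd.

By inductivity of $\gamma$-factors, there is a constant $C\ne0$ with $\mathcal E_{\Pi'}=C\,\mathcal E_\Pi\,\mathcal E_{\Pi\otimes\omega}$. By (1) and the identity $1-q^{2(s-1)}=(1-q^{s-1})(1+q^{s-1})$,
$$L_p(s,\Pi')=C\,L_p(s,\Pi)L_p(s,\Pi\otimes\omega),\qquad\mathcal E^*_{\Pi'}=2^{-e}C\,\mathcal E^*_\Pi\,\mathcal E_{\Pi\otimes\omega}(1,\mathbf 1).$$
Since $\omega_{\mathfrak p}\ne1$, formula (1) gives $L_p(1,\Pi\otimes\omega)\neq0$. The theorem for $\Pi'$, with matrix $\mathcal L'$, therefore gives the formula for $\Pi$ with $2^{-e}\det\mathcal L'$.

Corestriction maps $\mathcal S(\rho|_{G_{F'}})$ to $\mathcal S(\rho)$. On the target of $\mathrm{loc}$ it is restriction from $F_p'^\times$ to $F_p^\times$. This sends $\ell'_{\mathfrak p}$ to $2\ell_{\mathfrak p}$ and $o'_{\mathfrak p}$ to $o_{\mathfrak p}$. So $\mathcal L'/2$ is an $\mathcal L$-matrix of $\rho$, and its determinant is $2^{-e}\det\mathcal L'$. ∎

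### Corollary B

The representation $\Pi$ exists and is cuspidal by Newton–Thorne [NT]. It satisfies (Crit) and (Ord). Put $\rho_0=\rho\otimes\chi$. Since $f$ is not CM, $\rho_0$ is irreducible on $G_{K(\zeta_{p^\infty})}$ for every finite extension $K/F$.

For a CM field $K\supset F$ solvable over $F$, Thorne's theorem [T2, Theorem A] gives the vanishing of the adjoint Selmer group:
$$H^1_f\big(K^+,\ \wedge^2\rho_0\ \oplus\ \mathrm{Sym}^2\rho_0\otimes\epsilon_{K/K^+}\big)=0.$$
If $n$ is odd, $\rho_0$ is a summand of $\wedge^2\rho_0$, and we take $K^+$ to be the field cut out by $\chi$. If $n$ is even, $\rho_0$ is a summand of $\mathrm{Sym}^2\rho_0$, and we take $K$ to be the field cut out by $\chi$. In both cases $H^1_f(F,\rho)=0$. Now apply Theorem A. ∎

### Corollary C

Let $\mathsf q_{\mathfrak p}$ be the Tate period at $\mathfrak p$. The module $\mathrm{Fil}^0_{\mathfrak p}$ has a quotient that is an extension of $1$ by the cyclotomic character. Its class is a nonzero multiple of the Kummer class of $\mathsf q_{\mathfrak p}$. By local duality, every element of the image of $\mathrm{loc}$ vanishes on $\mathsf q_{\mathfrak p}$. So the $\mathcal L$-matrix is diagonal, with entries $\log_p\mathsf q_{\mathfrak p}/\operatorname{ord}_p\mathsf q_{\mathfrak p}$. These are nonzero because $\mathsf q_{\mathfrak p}\in\mathbb Q_p^\times$ is transcendental [BDGP]. ∎
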